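\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}

\def\FM{{\mathbb F}}\def\ZM{{\mathbb Z}}\def\RM{{\mathbb R}}
\def\AM{{\mathbb A}}\def\PM{{\mathbb P}}
\def\Bb{{\mathbf B}}\def\Gb{{\mathbf G}}\def\Lb{{\mathbf L}}
\def\Tb{{\mathbf T}}\def\Ub{{\mathbf U}}\def\Vb{{\mathbf V}}
\def\Xb{{\mathbf X}}\def\Yb{{\mathbf Y}}\def\Zb{{\mathbf Z}}\def\Eb{{\mathbf E}}
\def\BC{{\mathcal B}}\def\OC{{\mathcal O}}\def\LC{{\mathcal L}}
\def\ul{\underline}
\def\eps{\varepsilon}
\def\fin{~$\scriptstyle\blacksquare$\par\bigskip}
\def\pf{\noindent{\sc Proof}~- }
\def\head#1{\par\bigskip\noindent{\bf #1.} }
\long\def\stat#1#2{\par\bigskip\noindent{\bf #1.} {\it #2}\par\bigskip}

\begin{document}

\title{The affineness threshold \\ of a Deligne-Lusztig variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to every positive braid a growth rate $\lambda$, given by a piecewise
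linear recursion, and we prove that its Deligne-Lusztig variety is affine when
$q>\lambda$. This contains the criterion of Bonnaf\'e and Rouquier, and it also
covers the elements of maximal length in a twisted class. The bound is optimal
for each individual braid: if $q<\lambda$, affineness fails after a base change.
For a split group, the varieties attached to all powers of a braid are affine if
and only if $\lambda\le 1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gb$ be a connected reductive group over an algebraic closure $\FM$ of
$\FM_p$. Let $F:\Gb\to\Gb$ be an isogeny such that some power $F^\delta$ is the
Frobenius map of a {\it split} structure over a finite field. We write
$q^\delta$ for the cardinality of that field, so that $q>1$ is a real number.

We write $\BC$ for the flag variety, $(W,S)$ for the Weyl group, $B^+$ for its
braid monoid and $\ul w\in B^+$ for the lift of $w\in W$. For $I\subset S$, the
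longest element of $W_I$ is $w_I$, and we set $w_0=w_S$ and $\Delta=\ul w_0$. A
{\it gallery} of type $\beta=\ul s_1\cdots\ul s_r$ is a sequence of flags
$(B_0,\dots,B_r)$ such that $(B_{i-1},B_i)$ has relative position $s_i$. These
galleries form a variety $\OC(\beta)$, which depends only on $\beta$ up to
canonical isomorphism \cite{De}. The {\it Deligne-Lusztig variety} of $\beta$ is
$$\Xb(\beta,F)=\{(B_0,\dots,B_r)\in\OC(\beta)~|~B_r=F(B_0)\}.$$
For $\beta=\ul w$ it is the variety $\Xb(w)$ of \cite{DL}. Conversely,
$\Xb(\ul w_1\cdots\ul w_e,F)$ is the variety of the element $(w_1,\dots,w_e)$
for the group $\Gb^e$ and the isogeny $(g_i)\mapsto(g_2,\dots,g_e,F(g_1))$. We
put
$$\beta^{(n)}=\beta F(\beta)\cdots F^{n-1}(\beta)\qquad\text{and}\qquad
\Xb_n(\beta)=\Xb(\beta^{(n)},F^n).$$
We call the $\Xb_n(\beta)$ the {\it base changes} of $\Xb(\beta,F)$. Each of
them contains $\Xb(\beta,F)$ as a closed subvariety.

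\medskip

Affineness of $\Xb(w)$ was proved by Deligne and Lusztig for $q$ at least the
Coxeter number $h$ \cite[Theorem 9.7]{DL}. Orlik-Rapoport \cite{OR} and He
\cite{He2} proved it for $w$ of minimal length in its $F$-conjugacy class.
Bonnaf\'e and Rouquier derived the latter result from the following criterion
\cite[Theorem B]{BR}.

\stat{Theorem A (Bonnaf\'e-Rouquier)}{Suppose that $I\subset S$ is $F$-stable,
that $w\in W_I$, and that $\ul w^{(n)}\in\ul w_IB^+$ for some $n\ge1$. Then
$\Xb(w)$ is affine.}

Versions for partial flag varieties are due to Harashita \cite{Ha} and
Digne-Michel \cite{DM}. The preprint \cite{BHL} asserts that $\Xb(w)$ is always
affine, the announced reason being that the boundary of a Bott-Samelson
compactification supports an ample divisor. Such a divisor need not exist (see
the end of Section 5), and we shall see that in the present setting some
hypothesis is necessary.

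The hypothesis of Theorem A and the condition $q\ge h$ are both inherited by all
base changes. Our aim is to find the best criterion with this property.

\medskip

Fix an $F^\delta$-stable pinning, with Borel subgroup $\Bb=\Tb\Ub$, simple roots
$\alpha_s$, root homomorphisms $u_s$, $u_s^-$ and representatives $\dot s$. Fix
also root coordinates $(u_\alpha)_{\alpha>0}$ on $\Ub$. For a word
$(s_1,\dots,s_r)$ of $\gamma\in B^+$ and $z\in\AM^r$, set
$g_\gamma(z)=u_{s_1}(z_1)\dot s_1\cdots u_{s_r}(z_r)\dot s_r$. Moving $u\in\Ub$
across the factors one at a time gives
$$u\,g_\gamma(z)=g_\gamma(u\cdot z)\,\kappa_\gamma(u,z),\qquad
\kappa_\gamma(u,z)\in\Ub.$$
Let $d(\gamma)$ be the degree of the polynomial map $\kappa_\gamma$ in the
variable $u$. It is submultiplicative in $\gamma$, and we define
$$\lambda(\gamma)=\lim_{n\to\infty}d(\gamma^n)^{1/n}=\inf_n d(\gamma^n)^{1/n},
\qquad \lambda(\beta F)=\lambda(\beta^{(\delta)})^{1/\delta}.$$
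Proposition 4 computes $\lambda(\gamma)$ by a piecewise linear recursion that
does not involve $p$. Here is our main result.

\stat{Theorem B}{Let $\beta\in B^+$.
\begin{itemize}
\item[(a)] If $q>\lambda(\beta F)$, then $\Xb(\beta,F)$ and all its base changes
are affine.
\item[(b)] If $q<\lambda(\beta F)$, then there is $m\ge1$ such that
$\Xb_n(\beta)$ is not affine whenever $m$ divides $n$.
\end{itemize}}

Under the hypothesis of Theorem A one has $\lambda(\ul wF)\le1$, and for
arbitrary $w$ one has $\lambda(\ul wF)\le h-1$. So (a) contains both Theorem A
and the bound of Deligne and Lusztig. By (b), no criterion inherited by base
changes can apply below $\lambda(\beta F)$, for any $\beta$. The theorem does
not decide the case $q=\lambda(\beta F)$, and (b) does not determine the
smallest non-affine base change.

The hypothesis of Theorem A is also inherited by powers of the braid, with $F$
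fixed. For this property we obtain a necessary and sufficient condition.

\stat{Corollary C}{Assume that $F$ is a split Frobenius map. Then
$\Xb(\beta^n,F)$ is affine for every $n\ge1$ if and only if
$\lambda(\beta)\le1$. In particular, this property does not depend on $q$.}

Part (a) also yields a counterpart of the theorem on minimal length elements.

\stat{Corollary D}{If $w$ has maximal length in its $F$-conjugacy class, then
$\Xb(w)$ is affine.}

The proof of (a) uses a slice of the kind studied by He and Lusztig \cite{HL}.
The proof of (b) reads Lusztig data as valuations, as in \cite{Ka}. It then
compares $\Xb_n(\beta)$ with a Frobenius-twisted analogue of the upper bounds of
cluster theory \cite{BFZ}.

\section{Preliminaries}

\noindent{\bf Reduction to split groups.}
The variety $\Xb_n(\beta)$ is closed in
$\Xb_{n\delta}(\beta)=\Xb((\beta^{(\delta)})^n,F^{n\delta})$. So it suffices to
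prove Theorem B for split Frobenius maps. Until the end of Section 4, we
therefore take $\Gb$ split. We also take it semisimple and simply connected,
which changes neither $\BC$ nor $\Ub$. For $Q$ a power of $p$, the Frobenius map
over $\FM_Q$ is denoted by $F_Q$.

We identify $\BC$ with $\Gb/\Bb$ and write $\Bb^-$ for the flag $\dot w_0\Bb$.
The first and last projections $\OC(\gamma)\to\BC$ are affine morphisms. We
define $\gamma^*$ by $\Delta\gamma=\gamma^*\Delta$. A right divisor in $B^+$ is
called a {\it suffix}. For $I\subset S$, we write $\Lb_I\Vb_I$ for the Levi
decomposition of the standard parabolic subgroup.

\head{The cocycle}
Let $\chi_s:\Ub\to\AM^1$ be the homomorphism given by the coordinate
$u_{\alpha_s}$. For one letter, the definition of $\kappa$ reads
$$u\cdot z=z+\chi_s(u),\qquad
\kappa_s(u,z)=\dot s^{-1}u_s(-z-\chi_s(u))\,u\,u_s(z)\dot s.$$
For longer words we have
$$\kappa_{\gamma\gamma'}(u,(z,z'))=\kappa_{\gamma'}(\kappa_\gamma(u,z),z'),\qquad
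\kappa_\gamma(uu',z)=\kappa_\gamma(u,u'\cdot z)\,\kappa_\gamma(u',z).
\leqno{\boldsymbol{(1)}}$$
In particular $\kappa_\gamma(1,z)=1$ and
$d(\gamma\gamma')\le d(\gamma)d(\gamma')$, constants having degree $0$. For a
reduced word of $w$, the map $g_{\ul w}$ is an isomorphism onto
$(\Ub\cap\dot w\Ub^-\dot w^{-1})\dot w$. Hence a braid move only
reparametrizes $z$, and $d(\gamma)$ does not depend on the word.

Let $\Tb$ act on $z_j$ through the root $s_1\cdots s_{j-1}(\alpha_{s_j})$, and
let $w$ be the image of $\gamma$ in $W$. For $\tau\in\Tb$, put
$\tau^w=\dot w^{-1}\tau\dot w$. Then
$$\tau g_\gamma(z)=g_\gamma(\tau\cdot z)\tau^w,\qquad
\kappa_\gamma(\tau u\tau^{-1},\tau\cdot z)=\tau^w\kappa_\gamma(u,z)(\tau^w)^{-1}.
\leqno{\boldsymbol{(2)}}$$
We choose a cocharacter $\zeta_s$ of $\Tb$ orthogonal to $\alpha_s$ and positive
on the other simple roots. For $s,t\in S$, we set
$$K_{st}(\gamma)=\deg_a\chi_s\bigl(\kappa_\gamma(u_t(a),z)\bigr).$$

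\stat{Lemma 1}{We have $K_{st}(\gamma\gamma')\ge K_{ss'}(\gamma')K_{s't}(\gamma)$
for all $s,s',t\in S$.}

\pf Let $u=\kappa_\gamma(u_t(a),z)$. The expression
$\chi_s\kappa_{\gamma'}(\zeta_{s'}(\varpi)u\zeta_{s'}(\varpi)^{-1},z')$ is a
polynomial in $a,z,z',\varpi$. For each $\varpi\ne0$ its degree in $a$ is
$K_{st}(\gamma\gamma')$, by (1) and (2). At $\varpi=0$ it becomes
$\chi_s\kappa_{\gamma'}(u_{s'}(\chi_{s'}(u)),z')$, whose degree in $a$ is the
right-hand side.\fin

\noindent{\bf Weighted braids.}
Given a word $(s_1,\dots,s_r)$ of $\gamma$, the flags
$$B_j=u^-_{s_1}(c_1)\cdots u^-_{s_j}(c_j)\Bb\qquad(c_i\ne0)$$
provide birational coordinates $c_1,\dots,c_r$ on the variety of galleries of
type $\gamma$ starting at $\Bb$. A vector of {\it weights} $b\in\RM_{\ge0}^r$
defines a {\it monomial} valuation of $\FM(c_1,\dots,c_r)$: its value on a
polynomial is the least weight of a monomial occurring in it, $c_j$ having
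weight $b_j$. Note that $b_j$ is the {\it order of contact} of $B_{j-1}$ and
$B_j$, that is, the valuation of a local equation of the diagonal in the closure
of $\OC(\ul s_j)$.

A braid move changes the coordinates of the $m$ letters involved by the
birational map of \cite[Theorem 3.1]{BZ}, and fixes the others. By \cite[\S1.2
and \S3]{FG}, this map is, after adjoining torus coordinates, a composite of
monomial changes of coordinates and of mutations $x_i\mapsto x_i(1+x_k)^{e_i}$
$(i\ne k)$. Over any field, such maps take monomial valuations to monomial
valuations. They change the weights by a continuous, homogeneous, integral
piecewise linear map independent of $p$. The weights stay non-negative, because
the sum of the $c_j$ attached to a given letter is invariant.

The set $\LC(\gamma)$ of these valuations is therefore independent of the word,
and $\LC(\gamma\gamma')=\LC(\gamma)\times\LC(\gamma')$. We write $\|b\|$ for the
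sum of the weights of $b$ in a fixed word. If $\ul s$ is a suffix of $\gamma$,
we write $\eps_s(b)$ for the last weight of $b$ in a word ending with $s$. A
suffix $x$ of $\gamma$ is {\it null} for $b$ if the component of $b$ in $\LC(x)$
is zero.

\stat{Lemma 2}{The null suffixes of $b\in\LC(\gamma)$ are the suffixes of a
single element.}

\pf For a suitable order of the two letters, the last coordinate after a braid
move of length $m=2,3,4,6$ is respectively \cite[Theorem 3.1]{BZ}
$$c_1,\qquad\frac{c_1c_2}{c_1+c_3},\qquad\frac{c_1c_2c_3}{c_1c_2+(c_1+c_3)c_4},$$
$$\frac{c_1c_2c_3^2c_4c_5}
{c_1c_2c_3^2c_4+c_1c_2(c_3+c_5)^2c_6+(c_1+c_3)c_4c_5^2c_6}.$$
By inspection, if this function and $c_m$ both have valuation $0$, then all $m$
weights vanish. So if $\ul s$ and $\ul t$ are null, then so is
$\ul w_{\{s,t\}}$.

We argue by induction on the length of $\gamma$. If $\ul s$ is null, cancelling
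it shows that there is a greatest null suffix $x_s$ ending with $s$. If $\ul t$
is also null, then $\ul w_{\{s,t\}}$ is a suffix of $x_s$. So $x_s$ ends with
$t$ and is a suffix of $x_t$. By symmetry, $x_s=x_t$.\fin

Suppose that $y\gamma=\gamma'y$ in $B^+$. For $b\in\LC(y)$, let
$\sigma_\gamma b\in\LC(y)$ be the second component of
$(b,0)\in\LC(y\gamma)=\LC(\gamma')\times\LC(y)$. These maps commute with the
projections onto those suffixes of $y$ for which they are defined.

For $y=\Delta$, the map $\sigma_\gamma$ is defined for all $\gamma$, and
$\sigma_{\gamma\gamma'}=\sigma_{\gamma'}\sigma_\gamma$. To apply $\sigma_s$, one
takes a word of $\Delta$ beginning with $s^*$, deletes its first letter, and
appends $s$ with weight $0$. On integral points, these are Saito's reflections
\cite{Sa} extended to all Lusztig data; see also \cite{Pa}.

Let $f_t\in\LC(\Delta)$ have weights $(1,0,\dots,0)$ in a word beginning with
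$t^*$. Every suffix of $\Delta$ not ending with $t$ is a suffix of $\ul{w_0t}$,
hence is null for $f_t$.

Below, $\lesssim$ denotes an inequality up to a positive factor depending only
on $\Gb$, and $\asymp$ denotes such inequalities in both directions.

\stat{Lemma 3}{For $\gamma\in B^+$, $b\in\LC(\Delta)$ and $s,t\in S$, we have
\begin{itemize}
\item[(i)] $\eps_s(\sigma_\gamma f_t)=K_{st}(\gamma)$;
\item[(ii)] $\eps_s(\sigma_\gamma b)\lesssim\|b\|\max_tK_{st}(\gamma)$;
\item[(iii)] $d(\gamma)\asymp\max_t\|\sigma_\gamma f_t\|$.
\end{itemize}}

\pf Consider the generic gallery $(C_0,\dots,B_0,\dots,B_r)$ of type
$\Delta\gamma$, with the valuation $\nu=(b,0)$. Translating by a $\nu$-integral
element of $\Gb$, we may assume that $B_0=\Bb$. Then the $B_j$ are given by the
partial products of some $g_\gamma(z)$, where $z$ generates the field of the
last $r$ coordinates, and $C_0=u^{-1}\Bb^-$ for some $u\in\Ub$.

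Put $|u|=\max_\alpha(0,-\nu(u_\alpha))$. Let $D=\sum_tD_t$ be the ample divisor
complementary to the cell $\Ub\Bb^-$, and let $\nu(D)$ be the valuation of a
local equation of $D$ at $C_0$. We claim that
$$\eps_s(b)=\max(0,-\nu(\chi_s(u))),\qquad\|b\|\asymp\nu(D)\asymp|u|.
\leqno{\boldsymbol{(3)}}$$
The equality holds because, in a word ending with $s$, the flag preceding $\Bb$
is $u_s(-\chi_s(u))\dot s\Bb$. On the Bott-Samelson variety of $\Delta$, the
preimage of $D$ is the union of the divisors where two consecutive flags agree.
This gives $\|b\|\asymp\nu(D)$. Finally, the $u_\alpha$ have poles only along
$D$, and the line bundle of $D$ is generated by finitely many polynomials in the
$u_\alpha$. This gives $\nu(D)\asymp|u|$.

Now read the gallery as one of type $\gamma^*\Delta$. Its final part, of type
$\Delta$, runs from
$$u^{-1}g_\gamma(u\cdot z)\Bb^-=g_\gamma(z)\kappa_\gamma(u,z)^{-1}\Bb^-$$
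to $g_\gamma(z)\Bb$. For one letter this follows from
$u_s(z)\dot s\Bb^-=\dot s\Bb^-$, and the general case follows by induction.
Since $g_\gamma(z)$ is integral, (3) also holds with $(b,u)$ replaced by
$(\sigma_\gamma b,\kappa_\gamma(u,z))$.

Write $u=u_t(a)u_0$ with $u_0\in\ker\chi_t$. Then $(u_0,1/a)$ are coordinates at
the generic point of $D_t$, in which $D_t$ has equation $1/a=0$. By (1),
$$\kappa_\gamma(u,z)=\kappa_\gamma(u_t(a),u_0\cdot z)\,\kappa_\gamma(u_0,z).
\leqno{\boldsymbol{(4)}}$$
So $\chi_s\kappa_\gamma$ has a pole of order $K_{st}(\gamma)$ along
$D_t\times\AM^r$, and (ii) follows from (3).

Let $d_t=\deg_a\kappa_\gamma(u_t(a),z)\le d(\gamma)$. In the same way, the
coordinates of $\kappa_\gamma$ have poles of order $\lesssim d_t$ along
$D_t\times\AM^r$. As the section ring of $D$ is finitely generated, we get
$d(\gamma)\asymp\max_td_t$.

Take now $b=f_t$. The flag following $C_0$ is $u_0^{-1}\dot t\Bb^-$, so
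$\nu(a)=-1$, and $u_0$ depends only on the coordinates of weight $0$ of
$\Delta$. Thus the entries of $u_0\cdot z$ are algebraically independent and lie
in a subfield on which $\nu$ is trivial. Hence (3) and (4) give (i) and
$\|\sigma_\gamma f_t\|\asymp d_t$, which proves (iii).\fin

Part (iii) has the following immediate consequence.

\stat{Proposition 4}{We have
$\lambda(\gamma)=\lim_n\max_t\|\sigma_\gamma^nf_t\|^{1/n}$. In particular,
$\lambda(\gamma)$ depends only on $\gamma$ and the root system.}

\section{Proof of Theorem B (a)}

It is enough to show that $\Xb(\gamma,F_Q)$ is affine whenever
$Q>\lambda(\gamma)$. Let $C$ bound the degrees of the maps
$u\mapsto\tau^{-1}uv\tau$ of $\Ub$, for $v\in\Ub$ and $\tau\in\Tb$. Replacing
$(\gamma,Q)$ by $(\gamma^n,Q^n)$, we may assume that $Q>Cd(\gamma)$. Put
$F=F_Q$, and consider the affine variety
$$\Yb=\{(g,z)\in\Gb\times\AM^r~|~g^{-1}F(g)=g_\gamma(z)\}.$$
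The partial products of $gg_\gamma(z)$ define a morphism
$\pi:\Yb\to\Xb(\gamma,F)$. By Chevalley's theorem, a variety that is the image
of an affine variety under a finite morphism is affine. So it suffices to prove
that $\pi$ is finite and surjective.

Let $V$ be an affine open subset of $\Xb(\gamma,F)$ on which $B_0=g_0\Bb$ for
some morphism $g_0:V\to\Gb$. The gallery is then given by the partial products
of $g_0g_\gamma(z)$, and $F(g_0)=g_0g_\gamma(z)v\tau_0$. Here $z$, $v$ and
$\tau_0$ are morphisms from $V$ to $\AM^r$, $\Ub$ and $\Tb$. Write
$g=g_0(\tau u)^{-1}$. By (2), $\pi^{-1}(V)$ is the subvariety of
$V\times\Tb\times\Ub$ defined by
$$F(\tau)=\tau^w\tau_0,\qquad F(u)=\tau_0^{-1}\kappa_\gamma(u,z)v\tau_0.$$
By Lang's theorem, the first equation defines a finite covering of $V$. The
second is a system $u_\alpha^Q=P_\alpha(u)$, where the $P_\alpha$ have
coefficients in $\FM[V]$ and degree less than $Q$. It defines a free
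$\FM[V]$-module, with basis the monomials whose exponents are all less than $Q$.
So $\pi$ is finite and surjective, and (a) is proved.

\section{Proof of Theorem B (b)}

We prove the following statement. Applied to $\beta^{(\delta)}$ and
$\mu=q^\delta$, it gives (b).

\stat{Proposition 5}{Let $1\le\mu<\lambda(\beta)$. There is $m_0\ge1$ such that
$\Xb(\beta^N,F_Q)$ is not affine whenever $m_0$ divides $N$ and $Q\le\mu^N$.}

We first locate the growth in a single simple root. We then build a
two-parameter family of galleries, and glue copies of it into a cycle on which
the regular functions can be controlled.

\head{Growth along one simple root}
This step requires conjugating $\beta$.

\stat{Proposition 6}{Let $1\le\mu<\lambda(\beta)$. There exist $x\in W$,
$\beta'\in B^+$, $s\in S$ and $m\ge1$ such that $\ul x\beta=\beta'\ul x$,
$\ell(sx)>\ell(x)$ and $K_{ss}(\beta'^m)>\mu^m$.}

\pf Write $\lambda=\lambda(\beta)$. Among the suffixes $x$ of $\Delta$ with
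$x\beta\in B^+x$, choose a maximal chain $1=x_0,\dots,x_l=\Delta$. Write
$x_{i+1}=y_ix_i$ and $x_i\beta=\beta_ix_i$, so that
$y_i\beta_i=\beta_{i+1}y_i$. Let $N_i(n)$ be the maximum of
$\|\sigma_{\beta_i}^nb\|$ over the $b\in\LC(y_i)$ with $\|b\|=1$.

Decompose $b\in\LC(\Delta)$ into components $b_i\in\LC(y_i)$. To compute
$(\sigma_\beta^nb)_i$, one first rewrites $x_i\beta^n$ as $\beta_i^nx_i$, which
puts on $\beta_i^n$ weights depending only on $b_0,\dots,b_{i-1}$. One then
rewrites $y_i\beta_i^n$ as $\beta_{i+1}^ny_i$. Changes of words are Lipschitz
and fix $0$, so there is a constant $C_n$ with
$$\|(\sigma_\beta^nb)_i\|\le N_i(n)\|b_i\|+C_n\sum_{j<i}\|b_j\|.$$
Iterating this triangular system and using Proposition 4, we get
$\lambda^n\le\max_iN_i(n)$. Fix $i$ such that $N_i(n)\ge\lambda^n$ for
infinitely many $n$. Put $\ul x=x_i$, $y=y_i$, $\beta'=\beta_i$ and
$\sigma=\sigma_{\beta'}$. Let $J$ be the set of $s\in S$ such that $\ul s$ is a
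suffix of $y$. Then $\ell(sx)>\ell(x)$ for $s\in J$.

We claim that if $s\in J$ and $b\in\LC(y)$ satisfy $\eps_s(\sigma^jb)=0$ for all
$j\ge0$, then $b=0$. Let $v_j$ be the greatest null suffix of $\sigma^jb$
(Lemma 2), and let $v$ be the greatest common suffix of the $v_j$. It ends with
$s$. The greatest null suffix of $(\sigma^jb,0)\in\LC(y\beta')$ is $v_j\beta'$,
and $v_{j+1}$ is a null suffix of this same element. So $v$ is a suffix of every
$v_j\beta'$, and hence of $v\beta'$. By maximality of the chain, $v=y$. This
proves the claim.

By compactness and homogeneity, there are $j_0$ and $c>0$ such that
$$\max_{j\le j_0}\eps_s(\sigma^jb)\ge c\|b\|\qquad(s\in J,\ b\in\LC(y)).$$
Take a large $n$ with $N_i(n)\ge\lambda^n$, and an element $b$ realizing
$N_i(n)$. Apply the last inequality to $\sigma^nb$, and Lemma 3(ii) to $b$
extended by zero to $\Delta$. For each $s\in J$, we obtain $j(s)\le j_0$ and
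$t(s)\in S$ with
$$K_{s,t(s)}(\beta'^{\,n+j(s)})\ge c'\lambda^n>\mu^{n+j(s)},$$
where $c'>0$ does not depend on $n$. If $t\notin J$, then $y$ is null for $f_t$,
hence for all its iterates under $\sigma$. By Lemma 3(i), this forces
$t(s)\in J$. The map $s\mapsto t(s)$ thus has a cycle in $J$, and we conclude by
applying Lemma 1 along that cycle.\fin

\noindent{\bf Galleries over a punctured plane.}
Let $\PM_s=\Lb_{\{s\}}\Bb/\Bb\simeq\PM^1$. We write its points as $[a:a']$, so
that $[1:0]=\Bb$ and $u_s^-(c)[a:a']=[a:a'+ca]$. Let $X,Y$ be coordinates on
$\AM^2$, and put $\Omega=\AM^2\setminus\{0\}$.

A morphism $\phi:\Omega\to\BC$ extends to a surface $\Sigma$ obtained from
$\AM^2$ by blowing up points above $0$. The group $\mathrm{Pic}\,\Sigma$ is free
on the exceptional curves and carries the intersection form. Pullback of line
bundles defines an element $E$ of the tensor product of the coroot lattice with
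$\mathrm{Pic}\,\Sigma$. We fix a $W$-invariant scalar product on the coroot
lattice and set $\deg\phi=-(E,E)$. This does not depend on $\Sigma$.

Suppose for instance that $\phi=g[a:a']$, where $g\in\Gb(\FM[X,Y])$ and the
polynomials $a,a'$ have no common zero in $\Omega$. Then $\deg\phi$ is
$(\alpha_s^\vee,\alpha_s^\vee)$ times the intersection multiplicity of $a$ and
$a'$ at $0$.

\stat{Lemma 7}{The components $B_0,\dots,B_r$ of a morphism
$\Omega\to\OC(\gamma)$ all have the same degree.}

\pf We may assume that $\gamma=\ul s$. Extend $B_0$ and $B_1$ to the same
$\Sigma$, and let $E_0,E_1$ be the associated elements. The two flags are
sections of one $\PM^1$-bundle. Hence $E_1-E_0=\alpha_s^\vee\otimes E'$ for some
$E'$, and the divisor $Z$ where they agree satisfies
$2Z=\pm\langle\alpha_s,E_0+E_1\rangle$. Now $Z$ is exceptional, and
$E'\cdot Z=0$ because $B_0=B_1$ on $Z$. Therefore
$(E_1,E_1)-(E_0,E_0)=\pm(\alpha_s^\vee,\alpha_s^\vee)\,E'\cdot Z=0$.\fin

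\stat{Proposition 8}{Assume that $k=K_{ss}(\gamma)\ge1$. There are
$H\in\Gb(\FM[X,Y])$ and a morphism $\xi:\Omega\to\OC(\gamma)$ whose first flag
is $[X:Y^k]\in\PM_s$ and whose last flag is $H[Y:X^k]$.}

\pf Take a word of $\Delta\gamma=\gamma^*\Delta$ ending with $s$, and let
$b_1,\dots,b_L$ be the weights of $(f_s,0)$ in this word. They are integers, and
$b_L=k$ by Lemma 3(i). Substitute
$$c_i=\bar c_iX^{b_i}\quad(i<L),\qquad c_L=X^k/Y.$$
If the $\bar c_i$ are indeterminates, the $X$-adic valuation restricts to
$(f_s,0)$. So, in a word for $\ul s^*\cdot\ul{w_0s}\cdot\gamma$, the coordinates
$c'_1,\dots,c'_L$ have $X$-adic valuations $1,0,\dots,0$. This remains true for
a general choice of the $\bar c_i$ in $\FM^\times$, which we now fix.

The last flag of the resulting gallery has the form $H_1(X)[Y:X^k]$, with $H_1$
polynomial. In particular, the gallery is a morphism to $\OC(\Delta\gamma)$ on
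the whole open set $X\ne0$. In the second word, write it as
$(\Bb,C,\dots,B_0,\dots,B_r)$.

The part starting at $C$ is a map to $\OC(\ul{w_0s}\,\gamma)$. It is defined at
the generic point of $X=0$, since $c'_1$ is regular and the other $c'_i$ are
units there. Moreover, $B_r$ is defined on $\Omega$ and the last projection is
affine. By normality, this part of the gallery is defined on all of $\Omega$.

The flag $C=[1:c_1']\in\PM_{s^*}$ differs from $\Bb$ when $X\neq0$. So
$C=[M:X]$, where $M\in\FM[X,Y]$ is prime to $X$. Since $C$ is defined on
$\Omega$, we have $M(0,Y)=cY^{k'}$ with $c\in\FM^\times$. The coroots
$\alpha_s^\vee$ and $\alpha_{s^*}^\vee$ have the same length, so Lemma 7 gives
$k'=k$.

Let $\dot w$ represent $w_0s$. The variety of pairs $(C,B_0)$ in relative
position $w_0s$ with $C\in\PM_{s^*}$ is isomorphic to
$\Vb_{\{s^*\}}\times\PM_{s^*}$, through
$(v,l\Bb)\mapsto(l\Bb,vl\dot w\Bb)$ for $l\in\Lb_{\{s^*\}}$. Conjugation by
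$\dot w^{-1}$ takes $\Lb_{\{s^*\}}$ to $\Lb_{\{s\}}$ and $\alpha_{s^*}$ to
$\alpha_s$. For a suitable $\dot w$, we thus have $B_0=v\dot w[M:X]$, where now
$[M:X]\in\PM_s$. The morphism $v:\Omega\to\Vb_{\{s^*\}}$ extends to $\AM^2$,
because its target is affine.

Finally, $(M,X)$ is the image of $(X,Y^k)$ under a polynomial matrix with
non-zero constant determinant. So $B_0=H_0[X:Y^k]$ with $H_0\in\Gb(\FM[X,Y])$.
We take $\xi=H_0^{-1}(B_0,\dots,B_r)$.\fin

\noindent{\bf A cycle of exchange relations.}
Let $k\ge2$ and $n\ge3$. In the ring
$\Lambda=\FM[X_0^{\pm1},\dots,X_{n-1}^{\pm1}]$, put $X_n=X_0^Q$,
$X_{n+1}=X_1^Q$ and
$$X'_j=(X_{j-1}^k-X_{j+1}^k)/X_j\qquad(1\le j\le n).$$
Let $A_j\subset\Lambda$ be the subalgebra generated by $X_0,\dots,X_{n-1}$, by
$X'_j$, and by the $X_i^{-1}$ with $i\not\equiv j\pmod n$. The intersection
$A=\bigcap_jA_j$ contains all the $X_j$ and all the $X'_j$.

The inequality (5) in the next proof is an elementary form of the convexity
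along broken lines of \cite{GHKK}.

\stat{Proposition 9}{Fix $k$ and a real number $\mu_1$ with $1\le\mu_1<k$. If
$n$ is large enough and $Q\le\mu_1^n$, then $X_0A+X_1A\ne A$.}

\pf Put $q_1=Q^{1/n}$. For $\eta\in\RM^{\ZM/n}$, let $\nu_\eta$ be the monomial
valuation of $\Lambda$ with $\nu_\eta(X_j)=q_1^j\eta_j$. Let $(e_j)$ be the
standard basis of $\RM^{\ZM/n}$. Put
$$Z_j=(X_{j-1}/X_{j+1})^k,\qquad
L_j(\eta)=k(q_1^{-1}\eta_{j-1}-q_1\eta_{j+1}),$$
so that $\nu_\eta(Z_j)=q_1^jL_j(\eta)$. Let $0\ne f\in A$ and $\theta\ge0$. We
claim that, if $L_j(\eta)\ge\theta$ and $L_j(\eta')\le-\theta$, then
$$\nu_{\eta+\eta'+\theta e_j}(f)\ge\nu_\eta(f)+\nu_{\eta'}(f).
\leqno{\boldsymbol{(5)}}$$

Grade $\Lambda$ so that $X_j$ has degree $1$ and $X_i$ has degree $0$ for
$i\not\equiv j$. Let $M$ be a monomial of $f$, of degree $-r$. We must show that
$\nu_{\eta+\eta'}(M)-q_1^j\theta r$ is at least the right-hand side of (5). This
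is clear if $r\le0$. If $r>0$, the component of degree $-r$ of $f$ is divisible
by $(Z_j-1)^{\lceil r\rceil}$, because $f\in A_j$. So $f$ contains monomials
$MZ_j^{-i}$ and $MZ_j^{i'}$ with $i,i'\ge0$ and $i+i'\ge r$. Evaluating
$\nu_\eta$ on the first and $\nu_{\eta'}$ on the second proves (5).

Fix $\omega$ with $1<\omega<k/\mu_1$, and set
$$\rho=\frac{\omega}{kq_1},\quad\rho'=\frac{\omega q_1}{k},\quad
a=\frac{\rho'}{1+\rho\rho'},\quad a'=\frac{\rho}{1+\rho\rho'},\quad
\theta=\frac{1-\rho\rho'}{1+\rho\rho'}.$$
Then $\rho\le\rho'\le\omega\mu_1/k<1$ and $a+a'<1$. The number $\theta>0$
depends only on $\omega$ and $k$. Put $\Gamma_j=\rho^j$ and
$\Gamma_{-j}=\rho'^j$ for $j\ge0$. A direct computation gives
$$\Gamma_j=a\Gamma_{j+1}+a'\Gamma_{j-1}\quad(j\neq0),\qquad
\Gamma_0=a\Gamma_1+a'\Gamma_{-1}+\theta,$$
$$ak(q_1^{-1}\Gamma_0-q_1\Gamma_2)=\omega\theta,\qquad
a'k(q_1^{-1}\Gamma_{-2}-q_1\Gamma_0)=-\omega\theta.$$
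For $i\in\ZM/n$, define $\eta^i$ by $\eta^i_j=\sum_{l\in\ZM}\Gamma_{j-i+ln}$.
Then
$$\eta^i=a\eta^{i-1}+a'\eta^{i+1}+\theta e_i.$$
As $n\to\infty$, we have $L_i(a\eta^{i-1})\to\omega\theta$ and
$L_i(a'\eta^{i+1})\to-\omega\theta$, uniformly for $q_1\in[1,\mu_1]$. Since
$\omega>1$, inequality (5) applies for large $n$ and gives
$$\nu_{\eta^i}(f)\ge a\,\nu_{\eta^{i-1}}(f)+a'\,\nu_{\eta^{i+1}}(f).$$
Taking the minimum over $i$ and using $a+a'<1$, we get $\nu_{\eta^i}(f)\ge0$ for
all $i$. So $\nu_{\eta^0}$ is non-negative on $A$, while it is positive on $X_0$
and $X_1$.\fin

\noindent{\bf End of the proof of Proposition 5.}
Take $x,\beta',s,m$ as in Proposition 6, and put $k=K_{ss}(\beta'^m)$ and
$\mu_1=\mu^m$. Let $n$ be large enough for Proposition 9, let $N=mn$, let
$Q\le\mu^N$ and let $F=F_Q$. We assume that $\Xb=\Xb(\beta^N,F)$ is affine and
derive a contradiction.

Consider the variety of pairs $(B_\bullet,g)\in\OC(\beta^N)\times\Gb$ such that
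the last flag of $B_\bullet$ is $gF(B_0)$. By Lang's theorem, the map
$(B_\bullet,g_1)\mapsto(g_1B_\bullet,g_1F(g_1)^{-1})$ from $\Xb\times\Gb$ to
this variety is finite and surjective. So this variety is affine. Hence so is
the variety $\Zb$ of triples $(B'_0,B_\bullet,g)$, where $(B_\bullet,g)$ is such
a pair and $(B'_0,B_0)\in\OC(\ul x)$.

Let $V$ be the simple $\Gb$-module whose highest weight is the fundamental
weight attached to $s$. The flag $B'_0$ defines a line subbundle of
$\Zb\times V$, which splits because $\Zb$ is affine. We thus obtain a morphism
$\Pi:\Zb\to\mathrm{End}(V)$, of trace $1$, whose image at each point is the line
of $B'_0$.

\medskip

We now construct points of $\Zb$. Apply Proposition 8 to $\beta'^m$. In each
$A_j$, one of $X_i$ and $X_{i+1}$ is a unit, so $\xi(X_i,X_{i+1})$ is a gallery
defined over $A_j$. Its last flag is
$$H(X_i,X_{i+1})[X_{i+1}:X_i^k]=g_i[X_{i+1}:X_{i+2}^k],$$
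where $g_i=H(X_i,X_{i+1})u_s^-(X'_{i+1})\in\Gb(A)$. So the galleries
$g_0\cdots g_{i-1}\xi(X_i,X_{i+1})$, for $0\le i<n$, can be concatenated. They
form a gallery $B'_\bullet$ of type $\beta'^N$ over each $A_j$. It runs from
$B'_0=[X_0:X_1^k]$ to $gF(B'_0)$, where $g=g_0\cdots g_{n-1}$.

To pass from $\beta'$ to $\beta$, let $\Eb$ be the variety of pairs in
$\OC(\ul x)$ whose first flag lies in $\PM_s$. It is an
$\Lb_{\{s\}}$-homogeneous bundle over $\PM_s$ with fibre $\Bb x\Bb/\Bb$. The
cocharacter $\zeta_s$ is central in $\Lb_{\{s\}}$, and its weights on this fibre
are positive because $\ell(sx)>\ell(x)$. So the action of $\zeta_s(\varpi)$ on
$\Eb$ extends to $\varpi=0$, where it contracts $\Eb$ onto a section.

Let $R$ be one of the rings $A_j[[\varpi]]$ or $\Lambda[[\varpi]]$. Consider the
set of $\Phi\in\BC(R)$ with $(B'_0,\Phi)\in\Eb(R)$. It is non-empty, and it is
$\varpi$-adically complete because $\Eb\to\PM_s$ is affine. Given such a $\Phi$,
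append to $B'_\bullet$ the pair $(gF(B'_0),\,g\zeta_s(\varpi)F(\Phi))$. This
gives a gallery of type $\beta'^N\ul x=\ul x\beta^N$. Let $\Theta(\Phi)$ be the
flag reached after its initial part of type $\ul x$.

Modulo $\varpi$, the map $\Theta$ is constant. If $\Phi\equiv\Phi'$ modulo
$\varpi^i$ with $i\ge1$, then $F(\Phi)\equiv F(\Phi')$ modulo $\varpi^{i+1}$. So
$\Theta$ is a contraction and has a unique fixed point. This fixed point gives a
point $(B'_0,B_\bullet,g\zeta_s(\varpi))$ of $\Zb$ over $R[\varpi^{-1}]$. By
uniqueness, the points obtained for the various $j$ agree over
$\Lambda[[\varpi]][\varpi^{-1}]$.

\medskip

Choose a basis of $V$ in which the line of $[a:a']$ is spanned by
$(a,a',0,\dots,0)$. Evaluate $\Pi$ at the point just constructed, and take the
coefficient of $\varpi^0$. We get a matrix of trace $1$ with entries in
$\bigcap_jA_j=A$. Its columns are multiples of $(X_0,X_1^k,0,\dots,0)$. The
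multipliers lie in $A$, since one of $X_0$ and $X_1$ is a unit in each $A_j$.
Taking the trace gives $1\in X_0A+X_1^kA$, contrary to Proposition 9. This
completes the proofs of Proposition 5 and Theorem B.

\section{Proofs of the corollaries}

We return to the setting of the introduction.

\head{The earlier criteria}
Let $w\in W$. By (2), the coordinate of $\kappa_{\ul w}(u,z)$ attached to
$\alpha$ is homogeneous of weight $w(\alpha)$, while each variable $u_{\alpha'}$
or $z_j$ has a positive root as its weight. So this coordinate vanishes if
$w(\alpha)<0$. Otherwise its degree is at most the height of $w(\alpha)$. Hence
$d(\ul w)\le h-1$ and $\lambda(\ul wF)\le h-1$.

The same argument shows that $\kappa_{\ul w_I}$ takes its values in $\Vb_I$. If
$\gamma$ is a word in the letters of $I$ and $u\in\Vb_I$, then
$\kappa_\gamma(u,z)=g_\gamma(z)^{-1}ug_\gamma(z)$. The degree in $u$ of this map
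is bounded independently of $\gamma$, since $g_\gamma(z)\in\Lb_I$. Under the
hypothesis of Theorem A, the numbers $d(\ul w^{(n)})$ are therefore bounded, and
$\lambda(\ul wF)\le1<q$.

\head{Proof of Corollary C}
If $\lambda(\beta)\le1$, then $\lambda(\beta^n)\le1<q$ and Theorem B (a)
applies. Otherwise, apply Proposition 5 with $1<\mu<\lambda(\beta)$, $Q=q$ and
$N$ large.\fin

\noindent{\bf Proof of Corollary D.}
For $I\subset S$, put
$R_I=\Delta^2\ul w_I^{-2}=\ul{w_Iw_0}\cdot\ul{w_{I^*}w_0}$. For $v=w_Iw_0$ we
have $g_{\ul v}(z)\in\Vb_I\dot v$. So $\kappa_{\ul v}$ is the projection
$\Ub\to\Ub\cap\Lb_I$ followed by conjugation by $\dot v^{-1}$. Consequently
$\kappa_{R_I}$ is this projection followed by conjugation by an element of
$\Tb$, and $d(R_I)\le1$.

Let $F'$ be the automorphism $x\mapsto w_0F(x)w_0$ of $(W,S)$. Then $w'=ww_0$
has minimal length in its $F'$-conjugacy class. We use the following result of
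\cite{GM,GP,GKP,He1}, in the form assembled in \cite[\S4]{BR}. After a sequence
of length-preserving steps $w'\mapsto sw'F'(s)$, there are $e\ge1$ and non-empty
subsets $I_1\supseteq\cdots\supseteq I_l$ of $S$, with $l\ge0$, such that
$$\ul w'F'(\ul w')\cdots F'^{e-1}(\ul w')=\ul w_{I_1}^2\cdots\ul w_{I_l}^2.
\leqno{\boldsymbol{(6)}}$$
Each corresponding step $w\mapsto swF(s)$ preserves the length, so it is trivial
or a cyclic shift. Cyclic shifts do not affect affineness
\cite[Proposition 2]{BR}. We may thus assume that (6) holds and, after taking a
power, that $2\delta$ divides $e$.

The left-hand side of (6) divides $\Delta^e$, and the right-hand side is
divisible by $\ul s^{2l}$ for $s\in I_l$. Hence $2l\le e$. Let $\iota$ be the
automorphism of the braid group that inverts each generator. Since
$\ul w=\iota(\ul w')\Delta$, equation (6) gives
$$\ul w^{(e)}=\Delta^e\,\ul w_{I_1}^{-2}\cdots\ul w_{I_l}^{-2}
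=\Delta^{e-2l}R_{I_1}\cdots R_{I_l}.$$
As $d(\Delta)=0$, we get $d(\ul w^{(e)})\le1$, and Theorem B (a) applies.\fin

\noindent{\bf An example.}
In type $B_2$, let $S=\{s,t\}$ and $\beta=\ul t\,\ul s^2\,\ul t$. By
\cite[Theorem 3.1]{BZ}, we have $(0,1,0,0)_{tsts}=(1,0,0,e)_{stst}$ and
$(0,1,0,0)_{stst}=(1,0,0,e')_{tsts}$, where $\{e,e'\}=\{1,2\}$. Starting from
$f_s=(0,0,0,1)_{tsts}$, the four letters of $\beta$ give successively
$$(0,0,1,0)_{stst},\quad(0,1,0,0)_{tsts},\quad(0,0,e,0)_{tsts},\quad
(0,e,0,0)_{stst}=(e,0,0,2)_{tsts}.$$
So $\sigma_\beta^nf_s=2^{n-1}\sigma_\beta f_s$, while $\sigma_\beta f_t=0$.
Hence $\lambda(\beta)=K_{ss}(\beta)=2$. The variety $\Xb(\beta^n,F_Q)$ is
therefore affine if $Q>2^n$. For any fixed $\mu<2$, the proof of Proposition 5
(with $x=1$ and $m=1$) shows that it is not affine if $Q\le\mu^n$ and $n$ is
large.

\head{Ample divisors}
We finally justify the comment on \cite{BHL} made in the introduction. Take
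$\Gb$ split of type $G_2$, with $q=2$ and $w=sts$. Put
$a=-\langle\alpha_s,\alpha_t^\vee\rangle$ and
$a'=-\langle\alpha_t,\alpha_s^\vee\rangle$, so that $aa'=3$. The boundary of the
Bott-Samelson compactification of $\Xb(w)$ is the union of the divisors
$\partial_i=\{B_{i-1}=B_i\}$, for $i=1,2,3$.

The curve given by $B_0=B_1\in\PM_t$ and $B_2=B_3=F(B_0)$ has intersection
numbers $(-a,1+q,-aq)$ with these divisors. The curve given by $B_0=B_3=\Bb$ and
$B_1=B_2\in\PM_s$ has intersection numbers $(1,-a',1)$. The first curve plus $a$
times the second thus has intersection numbers $(0,0,-a)$, so no non-negative
combination of the $\partial_i$ is ample. The group $\Gb^F$ permutes the
components of each $\partial_i$ transitively. By averaging, no effective divisor
supported on the boundary is ample.

\begin{thebibliography}{GHKK}

\bibitem[BFZ]{BFZ} A. Berenstein, S. Fomin and A. Zelevinsky, Cluster algebras
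III: upper bounds and double Bruhat cells, {\it Duke Math. J.} {\bf 126} (2005).

\bibitem[BZ]{BZ} A. Berenstein and A. Zelevinsky, Total positivity in Schubert
varieties, {\it Comment. Math. Helv.} {\bf 72} (1997), 128--166.

\bibitem[BR]{BR} C. Bonnaf\'e and R. Rouquier, Affineness of Deligne-Lusztig
varieties for minimal length elements, {\it J. Algebra} {\bf 320} (2008),
1200--1206.

\bibitem[BHL]{BHL} P. Brosnan, J. Hong and D. Lee, Geometry of regular
semisimple Lusztig varieties, arXiv:2504.15868, version of July 2026.

\bibitem[De]{De} P. Deligne, Action du groupe des tresses sur une cat\'egorie,
{\it Invent. Math.} {\bf 128} (1997).

\bibitem[DL]{DL} P. Deligne and G. Lusztig, Representations of reductive groups
over finite fields, {\it Ann. of Math.} {\bf 103} (1976).

\bibitem[DM]{DM} F. Digne and J. Michel, Parabolic Deligne-Lusztig varieties,
{\it Adv. Math.} {\bf 257} (2014).

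\bibitem[FG]{FG} V. Fock and A. Goncharov, Cluster $\mathcal X$-varieties,
amalgamation and Poisson-Lie groups, in {\it Algebraic geometry and number
theory}, Progr. Math. {\bf 253} (2006); arXiv:math/0508408.

\bibitem[GKP]{GKP} M. Geck, S. Kim and G. Pfeiffer, Minimal length elements in
twisted conjugacy classes of finite Coxeter groups, {\it J. Algebra} {\bf 229}
(2000).

\bibitem[GM]{GM} M. Geck and J. Michel, ``Good'' elements of finite Coxeter
groups and representations of Iwahori-Hecke algebras, {\it Proc. London Math.
Soc.} {\bf 74} (1997).

\bibitem[GP]{GP} M. Geck and G. Pfeiffer, {\it Characters of finite Coxeter
groups and Iwahori-Hecke algebras}, Oxford University Press, 2000.

\bibitem[GHKK]{GHKK} M. Gross, P. Hacking, S. Keel and M. Kontsevich, Canonical
bases for cluster algebras, {\it J. Amer. Math. Soc.} {\bf 31} (2018).

\bibitem[Ha]{Ha} S. Harashita, On the affineness of distinguished
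Deligne-Lusztig varieties, {\it J. Algebra}.

\bibitem[He1]{He1} X. He, Minimal length elements in some double cosets of
Coxeter groups, {\it Adv. Math.} {\bf 215} (2007).

\bibitem[He2]{He2} X. He, On the affineness of Deligne-Lusztig varieties,
{\it J. Algebra} {\bf 320} (2008), 1207--1219.

\bibitem[HL]{HL} X. He and G. Lusztig, A generalization of Steinberg's cross
section, {\it J. Amer. Math. Soc.} {\bf 25} (2012).

\bibitem[Ka]{Ka} J. Kamnitzer, Mirkovi\'c-Vilonen cycles and polytopes,
{\it Ann. of Math.} {\bf 171} (2010).

\bibitem[OR]{OR} S. Orlik and M. Rapoport, Deligne-Lusztig varieties and period
domains over finite fields, {\it J. Algebra} {\bf 320} (2008), 1220--1234.

\bibitem[Pa]{Pa} E. Park, Braid group action on extended crystals,
arXiv:2207.11644.

\bibitem[Sa]{Sa} Y. Saito, PBW basis of quantized universal enveloping algebras,
{\it Publ. Res. Inst. Math. Sci.} {\bf 30} (1994).

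\end{thebibliography}

\end{document}
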